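\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathscr{H}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Index one minimal surfaces in positive scalar curvature]{Area and genus of index one minimal surfaces in positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest possible area of a closed, orientable, two-sided minimal surface of Morse index one in a three-manifold of scalar curvature at least $6$. It equals $8\pi^2/(3\sqrt3)$, which is more than the area of the equator of the unit sphere. It is attained by a totally geodesic equilateral torus, for a suitable metric on any closed three-manifold that admits positive scalar curvature.

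We also show that each such manifold has a metric of positive scalar curvature containing an embedded minimal surface of index one and genus four, and we give an example of genus five. Thus the genus bound of Ros for non-negative Ricci curvature does not extend to positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N^3,g)$ be a Riemannian manifold with scalar curvature $R$. Throughout this article a minimal surface $M$ in $N$ is closed, connected, orientable and two-sided. We write $\gamma$ for its genus, $K$ for its Gauss curvature and $A$ for its second fundamental form. Its Morse index is the index of the quadratic form
\begin{equation}\label{eq:Q}
Q(f)=\int_M|\nabla f|^2-qf^2,\qquad q=\mathrm{Ric}(\nu,\nu)+|A|^2=\tfrac12(R+|A|^2)-K .
\end{equation}

Ambrozio, Buzano, Carlotto and Sharp \cite{ABCS} used bubbling analysis to show that, when $R>0$, embedded minimal surfaces of bounded index subconverge smoothly and with multiplicity one, provided that their genus or their area is large enough. In index one, their results apply to each genus $\gamma\geq1$ on the three-sphere and, if $R\geq6$, to areas above $8\pi/3$. They compare the latter number with the bound $4\pi$ for the width obtained in \cite{MN}. This leads to a basic question: \textsl{which areas and which genera can an index one minimal surface have in positive scalar curvature?}

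For a fixed metric both quantities are bounded, by Chodosh--Ketover--Maximo \cite{CKM}. Caniato \cite{Can} has recently bounded them linearly in the index, with constants depending on the metric. For $R\geq6$ and index one, Marques and Neves \cite[Appendix A]{MN} proved that the area is at most $4\pi$ if the genus is even, and at most $16\pi/3$ if it is odd. The first value is attained by the equator of the unit sphere. Our first two theorems settle the question about the area, and show that the equator is not the extremal surface.

\begin{thm}\label{thm:area}
Let $M$ be an immersed minimal surface of index at most one in any Riemannian three-manifold. Then
\begin{equation}\label{eq:main}
\int_M\big(R+|A|^2\big)\leq\frac{16\pi^2}{\sqrt3},
\end{equation}
and the inequality is strict unless $M$ is a torus. In particular, if $R\geq6$ then
\[
\h^2(M)\leq\frac{8\pi^2}{3\sqrt3}=4\pi\cdot1.209\ldots,
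\]
and equality forces $M$ to be a totally geodesic torus along which $R=6$.
\end{thm}

\begin{thm}\label{thm:sharp}
Let $N^3$ be a closed manifold that admits a metric of positive scalar curvature. Then $N$ has a smooth metric with $R\geq6$ that contains an embedded, flat, totally geodesic torus of index one and area $8\pi^2/(3\sqrt3)$.
\end{thm}

Hence \eqref{eq:main} is the optimal analogue, in index one, of the inequality $\int_M(R+|A|^2)\leq8\pi$ of Schoen and Yau \cite{SY} for stable surfaces. No assumption on the topology of $N$ can improve it.

Let us turn to the genus. If the \textsl{Ricci} curvature is non-negative, Ros \cite{Ros06} proved that index one implies $\gamma\leq3$. Genus three occurs in a flat torus, by Ross \cite{Ross}, and for a positively curved metric on $\R\mathbb{P}^3$, by Ros \cite{Ros20}. It does not occur for embedded surfaces in spherical space forms with large fundamental group, by Viana \cite{Via}. To our knowledge, no index one minimal surface of genus larger than three was known in a closed three-manifold of positive \textsl{scalar} curvature.

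\begin{thm}\label{thm:genus}
\begin{enumerate}
\item Every closed three-manifold that admits a metric of positive scalar curvature admits one containing an embedded minimal surface of genus four, index one and nullity zero.
\item The connected sum of five copies of $S^1\times S^2$ has a metric of positive scalar curvature containing an embedded minimal surface of genus five, index one and nullity zero.
\end{enumerate}
\end{thm}

\begin{rmk}
Since the nullity is zero, these surfaces persist for an open set of metrics. In particular, the compact class of index one surfaces of genus four in $S^3$ considered in \cite{ABCS} is non-empty for an open set of metrics of positive scalar curvature. It is empty whenever the Ricci curvature is non-negative.
\end{rmk}

\begin{rmk}
Our answer is complete for the area but not for the genus. We do not determine the largest genus of an index one minimal surface in positive scalar curvature. The arguments below only place it between $5$ and $34$, and no effort was made to lower the second number. We also make no claim about optimal constants for higher index.
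\end{rmk}

The proof of Theorem \ref{thm:area} follows the method of Hersch and Yang--Yau \cite{YY}. For tori it rests on Nadirashvili's theorem \cite{Nad}, which has to be extended to potentials that change sign. In odd genus $\gamma\geq3$ the Yang--Yau bound is too weak to compete with the torus. There we use the osculating flag of a holomorphic curve, in the spirit of Ros \cite{Ros22} and Karpukhin--Vinokurov \cite{KV}.

The examples come from a deformation theorem of B\"ar and Hanke \cite{BH}. It lets us erase the second fundamental form of a minimal surface while keeping its metric. For Theorem \ref{thm:genus} this halves the potential of a minimal surface in flat space, from $-2K$ to about $-K$. We apply it to surfaces assembled from pieces of the Schwarz surfaces D and P. Flat models with singularities were used in a related way in \cite{Ros20}.

\section{Some ancillary results}\label{sec:anc}

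The mean curvature $H$ of a boundary is taken with respect to the outer normal $\eta$, so that $H=2$ for the unit ball of $\R^3$. Under a conformal change $\tilde g=u^4g$ one has
\begin{equation}\label{eq:conf}
\tilde R=u^{-5}(Ru-8\Delta u),\qquad \tilde H=u^{-3}(Hu+4\partial_\eta u).
\end{equation}

We shall use the following result of B\"ar and Hanke \cite[Section 3]{BH}.

\smallskip
\noindent\textbf{(BH)} \textsl{Let $W$ be a compact Riemannian manifold with $R>\rho$, let $g_0$ be the induced metric on a boundary component, and let $k$ be a symmetric tensor on that component with $\operatorname{tr}k\leq H$. For every sufficiently large $C$, the metric can be changed in an arbitrarily small neighbourhood of the component so that $R>\rho$ still holds and the metric has the form $dt^2+g_0-2tk-Ct^2g_0$ in a collar.}
\smallskip

In particular, two manifolds with $R>\rho$ can be glued along isometric boundary components whenever $H_1+H_2\geq0$, and the result has a smooth metric with $R>\rho$. It suffices to take $k=A_1$ on one side and $k=-A_1$ on the other, with the same $C$.

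\begin{prop}\label{pro:real}
Let $W_1,W_2$ be compact Riemannian three-manifolds with $R>\rho$ and $H\geq0$, whose boundaries are both identified isometrically with a surface $(M,g_0)$. Then $W_1\cup_MW_2$ has a smooth metric with $R\geq\rho$, equal to the given ones outside a small neighbourhood of $M$, for which $M$ is totally geodesic, has induced metric $g_0$, and satisfies $R=\rho$ along $M$. Its second variation is therefore
\[
Q(f)=\int_M|\nabla f|^2+\Big(K-\frac\rho2\Big)f^2 .
\]
\end{prop}

\begin{proof}
Apply (BH) with $k=0$ and the same $C$ on both sides. This gives a smooth metric with $R>\rho$ that equals $dt^2+(1-Ct^2)g_0$ near $M$. Let $R_0>\rho$ be the restriction of $R$ to $M$. By symmetry $R=R_0+O(t^2)$.

Fix a smooth even function $B$, compactly supported in $(-1,1)$, such that
\[
B(0)=0,\qquad B''(0)=1,\qquad B''(s)\leq1-cs^2\quad\text{for }|s|\leq1,
\]
for some $c>0$. Such a function exists because no lower bound is imposed on $B''$. For small $\delta>0$ put $u=1+\delta^2B(t/\delta)(R_0-\rho)/8$. Uniformly in $\delta$ we have $u=1+O(t^2)$, $\partial_tu=O(t)$ and
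\[
8\Delta u=(R_0-\rho)B''(t/\delta)+O(t^2).
\]
By \eqref{eq:conf}, the scalar curvature of $u^4g$ satisfies, for $|t|\leq\delta$,
\[
\tilde R-\rho=(R_0-\rho)\big(1-B''(t/\delta)\big)+O(t^2)\geq c\,(R_0-\rho)\frac{t^2}{\delta^2}-O(t^2).
\]
This is non-negative for small $\delta$, and $\tilde R=\rho$ at $t=0$. Since $u=1$ and $\partial_tu=0$ on $M$, the surface remains totally geodesic and keeps its metric. The last assertion follows from \eqref{eq:Q}.
\end{proof}

The next lemma produces manifolds to which the proposition applies.

\begin{lem}\label{lem:cone}
Let $W$ be a compact connected three-manifold with a flat polyhedral metric whose singular set is a non-empty graph in the interior of $W$. Assume that all cone angles are smaller than $2\pi$, and that $\partial W$ is smooth with $H\geq0$. Then $W$ has a smooth metric with $R>0$ and $H>0$ that induces the same metric on $\partial W$.
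\end{lem}

\begin{proof}
Remove disjoint balls of a small radius $\varrho$ centred at the vertices. Around an edge the metric is $dr^2+\beta^2r^2d\theta^2+ds^2$ with $\beta<1$. In a tube $\{r<\delta\}$, with $\delta\ll\varrho$, replace $\beta r$ by a smooth concave function $\phi$ on an interval $[r_1,\delta]$, where $\phi=r-r_1$ near $r_1$ and $\phi=\beta r$ near $\delta$. The new metric is smooth and has non-negative sectional curvature, and $R>0$ somewhere.

Outside the tubes, the unit normal of the sphere about a vertex has $r$-component $r/\varrho$. Inside each tube we continue the sphere as the rotationally symmetric graph $s=s(r)$ whose unit normal has $r$-component $\phi(r)/(\beta\varrho)$. Both principal curvatures of this graph equal $\phi'/(\beta\varrho)$. So each vertex is surrounded by a smooth umbilical sphere with principal curvature $\kappa>0$ and, by the Gauss equation, with $K\geq\kappa^2$. Let $W'$ be the part of the manifold outside these spheres. Along them $W'$ has $H=-2\kappa$. By the solution of Weyl's problem \cite{Nir}, each sphere is isometric to the boundary of a convex body in $\R^3$, and this body has $H\geq2\sqrt K\geq2\kappa$.

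On $W'$ solve $-\Delta v=1-CR$ with $v=0$ on $\partial W'$. Since $R\geq0$ and $R\not\equiv0$, the Hopf lemma gives $\partial_\eta v>0$ on all of $\partial W'$ once $C$ is large. For small $\varepsilon>0$, the conformal factor $u=1+\varepsilon v$ yields
\[
u^5\tilde R=8\varepsilon+R(1+\varepsilon v-8\varepsilon C)>0 .
\]
It leaves the boundary metric unchanged and strictly increases $H$.

On each convex body use the factor $1+\varepsilon'w$, where $-\Delta w=1$, $w=0$ on the boundary, and $0<\varepsilon'\ll\varepsilon$. This makes $R$ positive, and the sum of the two mean curvatures along each sphere remains positive. We conclude by gluing the bodies to $W'$ with (BH).
\end{proof}

Finally, we need an eigenvalue estimate. Let $\T\subset S^2$ be a face of the regular spherical tetrahedron, that is, an equilateral triangle with angles $2\pi/3$. Let $r$ be the distance from its centre. The inradius $r_0$ satisfies $\cos r_0=1/\sqrt3$, and $\cos r=1/3$ at the vertices. Let $\tilde\T$ be the double cover of $\T$ branched at the centre, with the pulled-back metric.

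\begin{lem}\label{lem:star}
Let $f\in H^1(\tilde\T)$ be continuous and have mean value zero on each circle $\{r=\mathrm{const}\leq r_0\}$. Then
\[
\int_{\tilde\T}|\nabla f|^2\geq\frac76\int_{\tilde\T}f^2 .
\]
\end{lem}

\begin{proof}
The circles have length $4\pi\sin r$. So on $D=\{r<r_0\}$ the Wirtinger inequality gives
\[
\int_D|\nabla f|^2\geq\int_Df_r^2+\frac{f^2}{4\sin^2r}.
\]
Put $c=\cos r$ and $y(c)=(5c-2)/6$. We use $f_r^2\geq Y(f^2)_r-Y^2f^2$ with $Y=y/\sin r$ and integrate by parts. As $f$ vanishes at the centre, we obtain
\begin{equation}\label{eq:inner}
\int_D|\nabla f|^2\geq\int_D\Big(y'+\frac{1/4-y^2}{1-c^2}\Big)f^2+\frac{y(1/\sqrt3)}{\sin r_0}\int_{\partial D}f^2 .
\end{equation}
The coefficient in the first integral equals
\[
\frac56+\frac{5(5c+1)}{36(1+c)},
\]
which is at least $7/6$ for $c\geq1/\sqrt3$.

The rest of $\tilde\T$ consists of six corner regions $E$. Each is bounded by an arc of $\partial D$ and by two geodesic segments issuing from a vertex. Let $\varsigma\leq r_0$ be the distance from that vertex, and put $X=-k\tan\varsigma\,\partial_\varsigma$ with $k=7/12$. Then $X$ is tangent to the two segments, and
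\[
-\operatorname{div}X-|X|^2=2k+k(1-k)\tan^2\varsigma\geq\frac76 .
\]
On the arc, the outer normal of $E$ is $-\partial_r$. The spherical law of cosines gives
\[
\langle\partial_r,\partial_\varsigma\rangle=\frac{1/3-\cos r_0\cos\varsigma}{\sin r_0\sin\varsigma},
\]
and therefore
\[
\langle X,-\partial_r\rangle=\frac{k}{\sin r_0}\Big(\frac1{3\cos\varsigma}-\frac1{\sqrt3}\Big)\geq-\frac{k}{\sin r_0}\Big(\frac1{\sqrt3}-\frac13\Big).
\]
Integrating $|\nabla f|^2\geq\langle X,\nabla f^2\rangle-|X|^2f^2$ over $E$, we find
\begin{equation}\label{eq:outer}
\int_E|\nabla f|^2\geq\frac76\int_Ef^2-\frac{k(1/\sqrt3-1/3)}{\sin r_0}\int_{\partial E\cap\partial D}f^2 .
\end{equation}
Since $y(1/\sqrt3)>0.147>0.143>k(1/\sqrt3-1/3)$, adding \eqref{eq:inner} and the six inequalities \eqref{eq:outer} proves the lemma.
\end{proof}

\section{The optimal area bound}

In this section $M$ is a closed connected orientable Riemannian surface of genus $\gamma$. We let $q$ be any smooth function on $M$, of arbitrary sign, such that the form $Q(f)=\int_M|\nabla f|^2-qf^2$ has index at most one.

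We begin with tori. Nadirashvili \cite{Nad} proved that $\lambda_1\cdot\mathrm{Area}\leq8\pi^2/\sqrt3$ for every smooth metric on the torus (see also \cite{Gir}). The idea of reducing to positive potentials by an auxiliary variational problem appears in \cite{GNS}.

\begin{lem}\label{lem:torus}
If $\gamma=1$, then $\int_Mq\leq8\pi^2/\sqrt3$.
\end{lem}

\begin{proof}
We may assume that $\int_Mq>0$. For a large integer $p$, minimize
\[
J(\psi)=Q(\psi)+\frac1p\int_M\psi^{2p}
\]
over $H^1(M)$. Since $J(1)<0$, there is a smooth positive minimizer $\psi$, and it satisfies $\Delta\psi+q\psi=\psi^{2p-1}$. Put $m=\max\psi$. The maximum principle gives $m^{2p-2}\leq\max q$. From $-(1-\frac1p)\int_M\psi^{2p}=J(\psi)\leq J(1)$ we get
\[
\int_M\psi^{2p}\geq\int_Mq-\frac{\h^2(M)}p .
\]
For every function $f$,
\[
Q(\psi f)=\int_M\psi^2|\nabla f|^2-\psi^{2p}f^2\leq m^2\int_M|\nabla f|^2-\int_M\psi^{2p}f^2 .
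\]
As $Q$ has index at most one, the metric obtained by multiplying that of $M$ by $\psi^{2p}$ has $\lambda_1\geq m^{-2}$. Hence $\int_M\psi^{2p}\leq m^2\cdot8\pi^2/\sqrt3$. Letting $p\to\infty$ completes the proof.
\end{proof}

For the other genera we use the following variant of the estimates in \cite{YY,Ros22,KV}.

\begin{lem}\label{lem:flag}
Suppose that $M$ has a holomorphic line bundle of degree $d$ with $n+1$ linearly independent holomorphic sections. Let $c_1>\dots>c_{n+1}$ be real numbers with arithmetic mean $\bar c$, and put $s_k=c_k-c_{k+1}$. Then
\[
\int_Mq\leq4\pi\,\frac{\sum_{k=1}^ns_k^2\,\big(kd+k(k-1)(\gamma-1)\big)}{\sum_{i=1}^{n+1}(c_i-\bar c)^2}.
\]
\end{lem}

\begin{proof}
The sections define a holomorphic curve $F$ in $\C\mathbb{P}^n$ that lies in no hyperplane. Its associated curves $F_k=F\wedge F'\wedge\dots\wedge F^{(k-1)}$ are given by Wronskians, so they have degrees
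\[
d_k\leq kd+k(k-1)(\gamma-1).
\]
Let $P_k$ be the orthogonal projection of $\C^{n+1}$ onto the $k$-dimensional subspace represented by $F_k$. It is a smooth function on all of $M$. The traceless Hermitian matrix
\[
\Phi=\sum_{k=1}^ns_k\Big(P_k-\frac{k}{n+1}I\Big)
\]
has the constant eigenvalues $c_i-\bar c$. In a unitary frame adapted to the osculating flag, the only non-zero entries of $dP_k$ are in the positions $(k,k+1)$ and $(k+1,k)$. Hence the $dP_k$ are mutually orthogonal. Since $\int_M|\nabla P_k|^2=4\pi d_k$, we have
\begin{equation}\label{eq:Phi}
|\Phi|^2=\sum_i(c_i-\bar c)^2,\qquad\int_M|\nabla\Phi|^2=4\pi\sum_ks_k^2d_k .
\end{equation}

Let $\varphi>0$ be the first eigenfunction of $Q$. We claim that $\int_M\varphi\,\Phi=0$ after replacing $F$ by $GF$ for a suitable $G\in SL(n+1,\C)$. Consider
\[
\Psi(G)=\sum_ks_k\int_M\varphi\log\frac{|GF_k|}{|F_k|}.
\]
If $a_1\geq\dots\geq a_{n+1}$ are the singular values of $G$, then $|GF_k|\geq a_1\cdots a_k\,|\langle F_k,\xi\rangle|$ for some decomposable unit $k$-vector $\xi$. For each such $\xi$, the section $\langle F_k,\xi\rangle$ is the Wronskian of $k$ linearly independent sections, so it is not identically zero. These holomorphic sections form a compact family. Therefore $\int_M\varphi\log(|\langle F_k,\xi\rangle|/|F_k|)$ is bounded below independently of $\xi$. As $a_1\cdots a_k\geq1$ for all $k$, it follows that
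\[
\Psi(G)\geq s_1\log a_1\int_M\varphi-C .
\]
Thus $\Psi$ attains its minimum. At a minimum point, differentiating in the direction of a traceless Hermitian matrix $B$ gives $\int_M\varphi\operatorname{tr}(B\Phi)=0$ for the transformed curve. This proves the claim.

The form $Q$ is non-negative on functions orthogonal to $\varphi$. Summing over the components of $\Phi$ gives $\int_Mq|\Phi|^2\leq\int_M|\nabla\Phi|^2$, and the lemma follows from \eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
By \eqref{eq:Q} and the Gauss--Bonnet theorem, the quantity
\[
\mathcal I:=\frac1{8\pi}\int_M\big(R+|A|^2\big)
\]
equals $\frac1{4\pi}\int_Mq+1-\gamma$. We have to compare it with $2\pi/\sqrt3=3.627\ldots$. If $\gamma=1$, Lemma \ref{lem:torus} gives $\mathcal I\leq2\pi/\sqrt3$.

For the other genera, recall the existence theorem of Brill--Noether theory \cite{KL}. It provides a line bundle as in Lemma \ref{lem:flag} whenever $(n+1)(\gamma-d+n)\leq\gamma$.

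\smallskip
\noindent\textsl{Case 1: $\gamma\in\{0,2,4\}$.} Take $n=1$, $d=\gamma/2+1$ and $(c_i)=(1,0)$. This gives $\mathcal I\leq2d+1-\gamma=3$.

\smallskip
\noindent\textsl{Case 2: $\gamma=3$.} Take $n=2$, $d=4$ and $(c_i)=(5,1,0)$. This gives
\[
\mathcal I\leq\frac{16\cdot4+12}{14}-2=\frac{24}7<3.43 .
\]

\smallskip
\noindent\textsl{Case 3: $\gamma\geq5$.} Put $\ell=\lfloor\gamma/5\rfloor\geq1$. Take $n=4$, $d=\gamma+4-\ell$ and $(c_i)=(40,13,4,1,0)$. Then $(s_k)=(27,9,3,1)$, and
\[
\sum ks_k^2=922,\qquad\sum k(k-1)s_k^2=228,\qquad\sum(c_i-\bar c)^2=1113.2 .
\]
Using $\gamma\leq5\ell+4$, we obtain
\begin{equation}\label{eq:large}
\mathcal I\leq\frac{922d+228(\gamma-1)}{1113.2}+1-\gamma=\frac{36.8\gamma+4573.2-922\ell}{1113.2}\leq\frac{4720.4-738\ell}{1113.2}.
\end{equation}
Hence $\mathcal I<3.58$.

\smallskip
This proves \eqref{eq:main}, with strict inequality when $\gamma\neq1$. The statements about the area follow at once.
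\end{proof}

The right-hand side of \eqref{eq:large} is negative for $\ell\geq7$. This gives the bound $\gamma\leq34$ in positive scalar curvature mentioned in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\Lambda\subset\R^2$ be the lattice generated by two vectors $v_1,v_2$ of length $4\pi/3$ that meet at the angle $\pi/3$, and let $M=\R^2/\Lambda$. This flat torus has area $8\pi^2/(3\sqrt3)$. Its first non-zero Laplace eigenvalue is $16\pi^2/(3|v_1|^2)=3$.

For $i=1,2$, choose Cartesian coordinates $(x,y)$ on $\R^2$ in which $v_i=(4\pi/3,0)$. With $k=3/(2\sqrt2)$, consider on $M\times[0,\pi/(4k))$ the metric
\[
dt^2+2\cos^2\Big(kt+\frac\pi4\Big)dx^2+2\sin^2\Big(kt+\frac\pi4\Big)dy^2 .
\]
It has constant curvature $k^2=9/8$, so $R=27/4>6$. As $t\to\pi/(4k)$ the circles in the direction of $v_i$ collapse, with cone angle $\sqrt2\,k\cdot4\pi/3=2\pi$. The completion is therefore a smooth solid torus $W_i$ with meridian $v_i$. Its boundary $\{t=0\}$ is isometric to $M$. It has $H=0$, because the area element of the level tori is $\cos(2kt)\,dx\,dy$.

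Since $v_1,v_2$ is a basis of $\Lambda$, the union $W_1\cup_MW_2$ is the three-sphere. Proposition \ref{pro:real} with $\rho=6$ gives a metric on it with $R\geq6$, in which $M$ is totally geodesic and $Q(f)=\int_M|\nabla f|^2-3f^2$. This form has index one.

For a general $N$, rescale a metric of positive scalar curvature so that $R>7$. Then form the connected sum with the sphere above, at a point far from $M$ where $R=27/4$. The construction of Gromov and Lawson \cite{GL} is local. It can be performed with an arbitrarily small loss in the lower bound for $R$ (see \cite{BD}), so the inequality $R\geq6$ is preserved.
\end{proof}

\section{Surfaces of genus four and five}

Let $M$ be a closed surface that is locally a non-planar minimal surface in $\R^3$. The pull-back of the round metric under the local Gauss maps is the globally defined conformal metric $-Kg_M$, which we call the \textsl{Gauss metric}. For both of our surfaces we will show that
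\begin{equation}\label{eq:gap}
\int_M|\nabla f|^2\geq\frac76\int_M(-K)f^2\qquad\text{whenever }\int_MKf=0 .
\end{equation}
This implies that the second eigenvalue of $-\Delta+K$ is positive. The first one is negative, as one sees by testing with a constant. Both properties survive a smooth small perturbation of the metric of $M$, and the subtraction of a small constant $\rho/2>0$ from the operator.

Thus it suffices to prove \eqref{eq:gap} and to exhibit $M$, with its metric or a nearby one, as the common boundary of two manifolds with $R>0$ and $H\geq0$. Proposition \ref{pro:real}, with $\rho>0$ small, then makes $M$ a minimal surface of index one and nullity zero.

\begin{proof}[Proof of Theorem \ref{thm:genus}, part (1)]
By taking connected sums \cite{GL} away from the surface, it is enough to treat $N=S^3$.

\smallskip
\noindent\textsl{The surface.} Let $T\subset\R^3$ be a tetrahedron whose faces $F_1,\dots,F_4$ have inner normals in the directions
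\[
(1,-1,0),\qquad(0,1,-1),\qquad(-1,-1,0),\qquad(0,1,1).
\]
Write $e_{ij}=F_i\cap F_j$. The dihedral angle is $\pi/2$ along $e_{13}$ and $e_{24}$, and $\pi/3$ along the other four edges.

We recall some classical facts (see \cite{Kar,Smy}). The tetrahedron $T$ is a fundamental domain for a reflection group of the Schwarz D surface. The part $P$ of that surface in $T$ is an embedded disc meeting the four faces orthogonally. It has its corners on $e_{12},e_{24},e_{34},e_{13}$, and it separates the edges $e_{23}$ and $e_{14}$ without meeting them. For one choice of the normal, the Gauss map sends $P$ homeomorphically onto the spherical rhombus
\[
\Omega=\{(x,y,z)\in S^2:\ |y|\leq-x,\ |y|\leq-z\}.
\]
The corners on $e_{12}$ and $e_{34}$ are flat points. They correspond to the two vertices $(-1,\mp1,-1)/\sqrt3$ of $\Omega$, where the angle is $2\pi/3$.

We reassemble these pieces according to a different, finite, group. Let
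\[
\Gamma=\Gamma_1\times\Gamma_2,\qquad\Gamma_1=\langle r_1,r_2\rangle,\qquad\Gamma_2=\langle r_3,r_4\rangle,
\]
where each factor is the dihedral group of order six, generated by two reflections. Take a copy $\{\sigma\}\times T$ for each $\sigma\in\Gamma$, and glue $\{\sigma\}\times T$ to $\{\sigma r_i\}\times T$ along $F_i$. The result is the Coxeter complex of $\Gamma$, namely the join of two hexagons. So it is a three-sphere with a flat polyhedral metric.

Six tetrahedra meet around each copy of $e_{12}$ and $e_{34}$, and four around each of the other edges. The total angle is therefore $2\pi$ around the copies of $e_{12},e_{34},e_{13},e_{24}$, and $4\pi/3$ around the copies of $e_{23},e_{14}$. The $36$ copies of $P$ fit together into a smooth connected embedded minimal surface $M$ that avoids the singular set. It has $72$ edges and $6+6+9+9=30$ vertices. Hence $\chi(M)=-6$, and $M$ has genus four.

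The surface $M$ divides the sphere into two connected regions, one containing the copies of $e_{23}$ and the other those of $e_{14}$. By Lemma \ref{lem:cone}, both regions have smooth metrics with $R>0$ and $H>0$ that induce the given metric on $M$.

\smallskip
\noindent\textsl{The inequality \eqref{eq:gap}.} Decompose $f=f_0+f_1+f_2$, where $f_0$ is the average of $f$ over $\Gamma$ and $f_0+f_2$ is the average of $f$ over $\Gamma_1$. The three terms are orthogonal for both sides of \eqref{eq:gap}, so we may treat them separately.

The function $f_0$ is determined by a function on $\Omega$ with mean value zero. The first non-zero Neumann eigenvalue of a convex domain in the unit sphere is at least $2$; this is proved in \cite{Esc} for smooth domains, and it extends to polygons by approximation. So $f_0$ satisfies \eqref{eq:gap}.

The function $f_1$ has average zero over $\Gamma_1$. Now $M$ is the union of six \textsl{stars}, each consisting of the six copies of $P$ around a corner on $e_{12}$. Since $\Gamma_1$ is normal in $\Gamma$, it preserves each star and fixes its centre. A star is isometric to a piece of the D surface around a flat point, and its Gauss map covers twice the union of the three rhombi obtained from $\Omega$ by permuting the coordinates. This union is the spherical triangle with vertices
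\[
(1,-1,-1)/\sqrt3,\qquad(-1,1,-1)/\sqrt3,\qquad(-1,-1,1)/\sqrt3 .
\]
It is a face of a regular spherical tetrahedron, and the only branching is over its centre. So in the Gauss metric each star is a copy of $\tilde\T$. As $\Gamma_1$ preserves the circles about the centre, $f_1$ has mean value zero on each of them. Lemma \ref{lem:star}, summed over the six stars, gives \eqref{eq:gap} for $f_1$.

The function $f_2$ has average zero over $\Gamma_2$. The same argument applies to it, with the stars around the corners on $e_{34}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}, part (2)]
Normalize the Schwarz P surface so that the translations preserving its two sides form the lattice $\Z^3$, and its flat points are
\[
\epsilon/4+\Z^3,\qquad\epsilon\in\{\pm1\}^3 .
\]
The normal at these points is $\epsilon/\sqrt3$. The inversions in the flat points preserve the surface and its Gauss map. Modulo $\Z^3$ they induce the hyperelliptic involution of a surface of genus three, and the Gauss map is the quotient map (see \cite{Kar,Ross}).

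Let $\Lambda=\{m\in\Z^3:\ m_1+m_2+m_3\text{ is even}\}$, and let $M\subset\R^3/\Lambda$ be the quotient of the P surface. It is a connected unbranched double cover of the genus three surface, so it has genus five.

Modulo $\Lambda$, the inversion $x\mapsto\epsilon/2+2m-x$ in a flat point depends only on the sign of $\epsilon_1\epsilon_2\epsilon_3$. We thus obtain two commuting involutions $\iota_+,\iota_-$ of $M$. The Gauss map of $M$ has degree four and is the quotient map by the group they generate. The fixed points of $\iota_\pm$ lie over the four points $\epsilon/\sqrt3$ with $\epsilon_1\epsilon_2\epsilon_3=\pm1$.

Tile $S^2$ by the four copies of $\T$ centred at the points with $\epsilon_1\epsilon_2\epsilon_3=1$. The other four branch values are the vertices of these triangles. Hence, in the Gauss metric, $M$ is tiled by eight copies of $\tilde\T$, on each of which $\iota_+$ acts as the deck transformation. By Lemma \ref{lem:star}, the inequality \eqref{eq:gap} holds for functions that are odd under $\iota_+$. In the same way it holds for functions that are odd under $\iota_-$. A function that is even under both involutions descends to the round sphere, where the first non-zero eigenvalue is $2$. This proves \eqref{eq:gap}.

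Let $W$ be the closure of one side of $M$ in the flat torus. It is a handlebody of genus five. For small $t>0$, the domain $W_t=\{x\in W:\ \mathrm{dist}(x,M)\geq t\}$ has
\[
H=\frac{-2Kt}{1+Kt^2}\geq0,\qquad H\not\equiv0 .
\]
Solve the Neumann problem
\[
-\Delta v=1\ \text{ in }W_t,\qquad\partial_\eta v=-bH\ \text{ on }\partial W_t,\qquad b=\frac{\mathrm{Vol}(W_t)}{\int_{\partial W_t}H}.
\]
By \eqref{eq:conf}, the conformal factor $u=1+\varepsilon v$ gives
\[
\tilde R=8\varepsilon u^{-5}>0,\qquad\tilde H=u^{-3}H(u-4\varepsilon b)\geq0
\]
for small $\varepsilon>0$. Choosing first $t$ and then $\varepsilon$ small, we make the boundary metric as close as we wish to that of $M$ in the smooth topology.

We finally apply Proposition \ref{pro:real} to two copies of this manifold. The double of a handlebody of genus five is the connected sum of five copies of $S^1\times S^2$, so the proof is complete.
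\end{proof}

\end{document}
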